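\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Od}{O^*(\sqrt\delta)}
\newcommand{\Oe}{O^*(\varepsilon)}

\begin{document}
\title{A note on blow-ups and homogeneous parts in triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a 3-uniform hypergraph on $N$ vertices with $\gamma N^h$ copies of an $h$-vertex hypergraph $H$ contains the blow-up of $H$ with parts of size $t$, once $\log N$ exceeds a fixed polynomial in $h$, $t$ and $\log(1/\gamma)$. The earlier bounds on $N$ are double exponential in $h$ or in $\log(1/\gamma)$. The method also shows that every $q$-coloring of the triples of an $N$-set has $h$ disjoint parts of size $(\log N)^{\Omega_{q,h}(1)}$ in which the color of each triple meeting at least two parts is determined by how it meets them. In both results the single exponential growth rate is best possible.
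\end{abstract}

\section{Introduction}

The \emph{blow-up} $H[t]$ of a hypergraph $H$ has $t$ copies of each vertex of $H$, and all transversal copies of each edge. For $t\ge2$ and $0<\gamma\le 1/2$, let $b(h,t,\gamma)$ be the least integer with the following property. If $N\ge b(h,t,\gamma)$, then every $N$-vertex 3-graph with at least $\gamma N^h$ labeled copies of an $h$-vertex 3-graph $H$ contains $H[t]$.

For graphs, Nikiforov \cite{N} showed that a positive density of copies of $H$ forces a blow-up of logarithmic size (see \cite{FWZ} for the dependence on the density). R\"odl and Schacht \cite{RS} raised the problem for hypergraphs. A theorem of Erd\H os \cite{E} and a recent argument of Mubayi \cite{M} give, respectively,
\[
\log b(h,t,\gamma)=O\big(t^{h-1}\log(1/\gamma)\big)\qquad\text{and}\qquad \log b(h,t,\gamma)=O(h^3t^2/\gamma).
\]
Mubayi's bound has the right order when $h$ and $\gamma$ are fixed. However, random 3-graphs only give a lower bound of order $t^2\log(1/\gamma)$, and each upper bound is exponential in one of $h$ and $\log(1/\gamma)$. For example, take $t=h$ and let $\gamma=2^{-\binom h3}$ be the clique density of a random 3-graph. Then both bounds on $b$ are double exponential. Our first result removes the extra exponential.

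\begin{theorem}\label{blow}
There is an absolute constant $C$ such that $\log b(h,t,\gamma)\le (ht+\log(1/\gamma))^C$.
\end{theorem}

The proof shows more: one can alternate between blowing up and imposing new conditions, with losses that add instead of multiplying. We apply this to Ramsey theory.

\begin{definition}
In a coloring of triples, disjoint sets $U_1,\dots,U_h$ are \emph{homogeneous parts} if the color of a triple $T\subset\bigcup U_i$ meeting at least two of them depends only on $(|T\cap U_1|,\dots,|T\cap U_h|)$.
\end{definition}

Suppose that we want parts of size $n$ in a $q$-coloring, with $q$ and $h$ fixed. If only the triples meeting three parts are to be controlled, then $2^{O(n^2)}$ vertices suffice, by a theorem of Conlon, Fox and Sudakov \cite{CFS}. If the triples inside the parts are to be controlled as well, then for $q\ge4$ the stepping-up construction of Erd\H os and Hajnal (see \cite{GRS}) shows that $2^{2^{\Omega(n)}}$ vertices are needed, matching the bound of Erd\H os and Rado \cite{ER}. We show that the triples inside the parts are the only cause of the second exponential.

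\begin{theorem}\label{parts}
For all $q,h\ge 2$ there is $C=C(q,h)$ such that, if $n\ge2$ and $N\ge 2^{n^C}$, then every $q$-coloring of the triples of $[N]$ has $h$ homogeneous parts of size $n$.
\end{theorem}

Let $R_q(2,n)$ be the least $N$ such that every $q$-coloring of the edges of the Cartesian product $K_N\square K_N$ has an $n\times n$ subgrid that is monochromatic in each direction. Gir\~ao, Kronenberg and Scott \cite{GKS} proved a double exponential upper bound, while a random coloring gives $R_q(2,n)\ge2^{\Omega(n^2)}$. The case $h=2$ closes this gap.

\begin{corollary}\label{grid}
For every fixed $q\ge2$, we have $R_q(2,n)=2^{n^{\Theta(1)}}$.
\end{corollary}

We use the principle, due to Kelley and Meka \cite{KM} and Kelley, Lovett and Meka \cite{KLM}, that upper bounds on densities yield lower bounds through positivity of tensor powers. Filmus, Hatami, Hosseini and Kelman \cite{FHHK} used it to count subgraphs of sparse graphs, and Lemmas \ref{tensor} and \ref{graph} are variants of these arguments. Lemma \ref{cyl} follows the duality between entropy and hypercontractivity of Ahlswede and G\'acs \cite{AG}. Copying one vertex onto its whole class is Zykov's symmetrization, which is also the basic operation in \cite{M}. The main new steps are a regularization that preserves the copies of $H$ (Lemma \ref{ref}) and a counting lemma for triples whose error is polynomial in the number of vertices (Lemma \ref{count}).

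\section{Proof of Theorem \ref{blow}}

Logarithms are natural, and $D(\cdot\|\cdot)$ denotes relative entropy. For a distribution $p$ and a measure $p'$ we have $\E_p(\log(p'/p))_+\le \|p'\|_1$. If $p'$ is a distribution, it follows that $\E_p(\log(p/p'))_+\le D(p\|p')+1$.

Let $M$ be a sufficiently large integer, and set
\[
\eps=M^{-C_1},\quad \eta=\eps^{C_2},\quad \delta=\eta^{C_3},\quad \zeta=\delta^{C_4},\quad\lambda=\zeta^{C_5},\quad \tau=\exp(-\lambda^{-1/3}),
\]
where $C_1,\dots,C_5$ are sufficiently large absolute constants, chosen in this order. We write $O^*(x)$ for a quantity of absolute value at most $M^Cx$, where $C$ is absolute and independent of $C_1,\dots,C_5$. A quantity is \emph{negligible} if its absolute value is at most $\exp(-\Omega(1/\zeta))$. It stays negligible when multiplied by $\exp(O^*(\delta^{-2}))$.

A \emph{system} $\cH$ on a set $V$, where $4\le |V|\le M$, assigns a set $\cH_T\subset[N]^T$ to each triple $T\subset V$. A \emph{solution} is a point $x\in[N]^V$ with $x_T\in\cH_T$ for all $T$. Given $\sigma:V'\to V$, the system $\sigma^*\cH$ on $V'$ gives $T$ the constraint $\cH_{\sigma T}$ if $\sigma$ is injective on $T$, and no constraint otherwise. A \emph{face} is a set of size $1$, $2$ or $3$.

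Let $u$ be the uniform distribution on $[N]^V$. Consider a distribution $\mu$ on the solutions, a product distribution $f=\prod f_i$, and a function $g=\prod_{i<j}g_{ij}(x_i,x_j)$ with $0\le g_{ij}\le1$ and $Z=\E_fg>0$. Put $\pi=gf/Z$ and
\[
J(\mu,f,g)=D(\mu\|\pi)+\eta D(\mu\|f)+\zeta\,\E_\mu\log(1/g)+\lambda D(\mu\|u).
\]
Let $\Phi(\cH)$ be the infimum of $J$, and $\infty$ if there are no solutions.

\begin{lemma}\label{basic}
If the solutions of $\cH$ have density $\gamma$, then $\lambda\log(1/\gamma)\le\Phi(\cH)\le2\log(1/\gamma)$. If they are partitioned into the solution sets of $Q$ systems, then one of these systems has $\Phi\le\Phi(\cH)+2\log Q$.
\end{lemma}
\begin{proof}
The lower bound holds since $D(\mu\|u)\ge\log(1/\gamma)$. For the upper bound, take $f=u$, $g=1$, and $\mu$ uniform on the solutions. Finally, conditioning $\mu$ on the part containing $x$ raises $J$ by at most $(1+\eta+\lambda)\log Q$ on average.
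\end{proof}

Both theorems will be derived from the next statement, which distributes $\Phi$ among the faces.

\begin{theorem}\label{cost}
Let $\cH$ be a system on $V$ with $\Phi(\cH)\le M$, and let $E=10(|V|^3+\log M)$. There are numbers $c(S)\ge0$, indexed by the faces $S\subset V$, such that $\sum_Sc(S)\le\Phi(\cH)+E$ and, for every $\sigma:V'\to V$ with $4\le|V'|\le M$,
\[
\Phi(\sigma^*\cH)\le c(\sigma)+E.
\]
Here $c(\sigma)$ is the sum of $c(\sigma S)$ over the faces $S\subset V'$ on which $\sigma$ is injective.
\end{theorem}

To deduce Theorem \ref{blow}, let $\cH$ be the system requiring each edge of $H$ to map to an edge of the host, with unconstrained variables added if $h<4$. Choose $M$ to be a large constant multiple of $ht+\log(1/\gamma)$, rounded up, and let $\sigma$ be $t$-to-one. Then $\Phi(\cH)\le M$ and $\Phi(\sigma^*\cH)\le t^3(M+E)+E$. By Lemma \ref{basic}, the solutions of $\sigma^*\cH$ have density at least $\exp(-M^{O(1)})$. The points with a repeated coordinate have density at most $M^2/N$. So if $\log N\ge M^C$, some solution is injective, and it is a copy of $H[t]$.

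The rest of this section proves Theorem \ref{cost}. Put $m=|V|$ and $\Phi=\Phi(\cH)$.

\subsection{A minimizer and its pair marginals}

Since $0\le D(\mu\|\pi)=D(\mu\|f)+\E_\mu\log(1/g)+\log Z$, the condition $J\le M+1$ implies $\log(1/Z)\le 3M/\zeta$. By compactness and lower semicontinuity, the infimum is therefore attained. Let $s=1+\eta+\lambda$. A \emph{cylinder intersection} is a set defined by conditions that each involve at most two coordinates. A \emph{box} is a product set.

\begin{lemma}\label{cyl}
Fix $f,g$, and let $\mu$ minimize $J(\cdot,f,g)$, with finite value $\Phi'$. Then $J(\nu,f,g)=\Phi'+sD(\nu\|\mu)$ for every distribution $\nu$ on the solutions. If a cylinder intersection $C$ lies in a box $B$, then
\[
\mu(C)^s\le e^{\Phi'-\Phi}\,\pi(C)f(B)^\eta .
\]
\end{lemma}
\begin{proof}
Expanding $J$ gives the identity, with $\mu$ proportional to $(\pi f^\eta g^\zeta)^{1/s}$ on the solutions. If $\mu(C)>0$, then
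\[
\Phi\le J\big(\mu(\cdot|C),f(\cdot|B),g1_C\big)=\Phi'-s\log\mu(C)+\log\pi(C)+\eta\log f(B).\qedhere
\]
\end{proof}

From now on $(\mu,f,g)$ is a minimizer of $J$. Subscripts on a measure denote its marginals, and $\E$ without a subscript refers to independent variables with the laws $f_i$.

Multiply $g_{ij}$ by $e^{-\theta}$ at a single point and differentiate $J$ at $\theta=0^+$. This gives $\pi_{ij}\le(1+\zeta)\mu_{ij}$ pointwise. Now apply Lemma \ref{cyl} to a rectangle $A\times B$ in the coordinates $i,j$. Writing $y=f_i(A)f_j(B)$, we obtain
\begin{equation}\label{rect}
\mu_{ij}(A\times B)\le(1+\zeta)^{1/\eta}y^{1-\lambda/\eta}\le(1+\delta)y+\tau .
\end{equation}
The last inequality holds for all $y\in[0,1]$, as one sees by comparing $y$ with $\exp(-\lambda^{-1/2})$.

\begin{lemma}\label{prune}
There are sets $P_i\subset[N]$ with $f_i(P_i)\ge1-3\sqrt\delta$, and a distribution $\nu$ obtained by conditioning $\mu$ on an event of probability $1-\Od$, such that the functions $W_{ij}=\nu_{ij}/(f_if_j)$ satisfy:
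\begin{enumerate}
\item $W_{ij}$ is supported on $P_i\times P_j$ and is at most $e^{1/\delta^2}$, and $g_{ij}\ge e^{-1/\zeta^2}$ on its support.
\item $\E[W_{ij}a(x_i)b(x_j)]\le(1+\Od)\E a\,\E b+2\tau$ for all $[0,1]$-valued $a,b$.
\item $\E_{x_j}W_{ij}(v,x_j)=1+\Od$ for all $v\in P_i$ outside a set of negligible $f_i$-measure.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu^0$ be the restriction of $\mu$ to the points at which $\mu_{ij}\le e^{1/(2\delta^2)}f_if_j$ and $g_{ij}\ge e^{-1/\zeta^2}$ for all $i<j$. We have $D(\mu\|f)\le M/\eta$ and $\E_\mu\log(1/g)\le M/\zeta$, so $\mu^0$ has mass at least $1-\delta$ by Markov's inequality. Let $P_i=\{v:\mu^0_i(v)\ge(1-\sqrt\delta)f_i(v)\}$. By \eqref{rect},
\[
1-\delta\le(1+\delta)f_i(P_i)+\tau+(1-\sqrt\delta)f_i(P_i^c).
\]
Hence $f_i(P_i^c)\le3\sqrt\delta$ and $\mu_i(P_i^c)\le4\sqrt\delta$. Let $\nu$ be the normalized restriction of $\mu^0$ to $\prod P_i$.

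Part 1 is immediate, and part 2 follows from \eqref{rect} by integrating over the level sets of $a$ and $b$. Taking $b=1$ gives the upper bound in part 3. For the lower bound, \eqref{rect} shows that the vertices $v$ with $\mu_{ik}(\{v\}\times P_k^c)>5\sqrt\delta f_i(v)$ have $f_i$-measure at most $\tau/\sqrt\delta$. If $v\in P_i$ is not such a vertex for any $k$, then $\E_{x_j}W_{ij}(v,x_j)=\nu_i(v)/f_i(v)\ge1-6m\sqrt\delta$.
\end{proof}

\subsection{Counting with pair weights}

A \emph{cover} is a simplicial complex $\cK$ with at most $\zeta^{-3}$ faces, each of size at most $3$, together with a map $\sigma$ from its vertices to $V$ that is injective on every face. Each vertex $v$ carries an independent variable with law $f_{\sigma v}$, and each pair $S\in\cK$ has weight $W_{\sigma S}(x_S)$. Triples will later receive weights bounded by $e^{1/\eps^2}$. Let $W_\cK$ be the product of all the weights, and let $w(\cK)=\E W_\cK$.

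Suppose that $\cK$ has no triples and $S\in\cK$ is a pair. Let $\Psi$ be a product of $[0,1]$-valued functions, none of which involves both variables of $S$. Fixing the other variables and using Lemma \ref{prune}(2), we can delete $S$:
\begin{equation}\label{del2}
\E[W_\cK\Psi]\le(1+\Od)\,\E[W_{\cK-S}\Psi]+\tau^{2/3}.
\end{equation}
Our lower bounds will come from the polynomial
\[
k(F,G)=\tfrac18(3+3F+3G-FG).
\]

\begin{lemma}\label{tensor}
Let $y,z_1,z_2$ be independent random variables. Let $\omega(y)$, $p_1(y,z_1)$, $p_2(y,z_2)$, and $F_l(y,z_1)$, $G_l(y,z_2)$ for $l\in I$, be nonnegative. Then
\[
\E\Big[\omega p_1p_2\prod_{l\in I}k(F_l,G_l)\Big]\le\max_{I'\subset I}\max\Big\{\E\Big[\omega p_1p_1'\prod_{l\in I'}F_lF_l'\Big],\ \E\Big[\omega p_2p_2'\prod_{l\in I'}G_lG_l'\Big]\Big\},
\]
where a prime means that $z_1$ or $z_2$ is replaced by an independent copy.
\end{lemma}
\begin{proof}
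Let $v(F)=\frac12(\sqrt3,F)$ and $U=\frac12\left(\begin{smallmatrix}1&\sqrt3\\ \sqrt3&-1\end{smallmatrix}\right)$. Then $U$ is orthogonal and $k(F,G)=\langle v(F),Uv(G)\rangle$. Put $\xi_1=\E_{z_1}[p_1\bigotimes_l v(F_l)]$ and $\xi_2=\E_{z_2}[p_2\bigotimes_l v(G_l)]$. The left side equals
\[
\E_y[\omega\langle\xi_1,U^{\otimes I}\xi_2\rangle]\le\big(\E_y\omega|\xi_1|^2\cdot\E_y\omega|\xi_2|^2\big)^{1/2}.
\]
Since $\langle v(F),v(F')\rangle=\frac34+\frac14FF'$, each factor is a convex combination of the terms in the maximum.
\end{proof}

\begin{lemma}\label{graph}
Let $\cK$ be a cover with no triples and at most $M$ vertices. Let $U$ be empty or span a clique on at least two vertices, and let $0\le\Psi(x_U)\le1$. Then, up to a negligible additive error,
\[
\E[W_\cK\Psi]=(1+\Od)\,\E[W_{\cK[U]}\Psi].
\]
\end{lemma}
\begin{proof}
The upper bound follows from \eqref{del2}. For a vertex $v$ and a nonempty set $A$ of its neighbors, let $F_A$ be the product of the weights between $v$ and $A$, and put $d_A(x_A)=\E_{x_v}F_A$. We claim that $d_A\ge1-\Od$ on $\prod_{a\in A}P_{\sigma a}$, outside a negligible set. For $|A|=1$ this is Lemma \ref{prune}(3).

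Otherwise split $A$ into nearly equal sets $A_1,A_2$, and let $Q=\E_{x_v}k(F_{A_1},F_{A_2})$ and $r=2\lceil1/(\delta\zeta)\rceil$. Apply Lemma \ref{tensor}, with $y$ consisting of $r$ copies of $x_v$, and then \eqref{del2}. This gives $\E Q^r\le(1+\Od)^r$. By Markov's inequality, $Q\le1+\Od$ outside a negligible set. Equivalently,
\[
1-d_A\le3(1-d_{A_1})+3(1-d_{A_2})+\Od .
\]
The recursion has depth at most $\lceil\log_2M\rceil$, so it loses a factor polynomial in $M$. This proves the claim.

Now restrict each $x_v$ to $P_{\sigma v}$ and integrate out the vertices outside $U$ one at a time. At each step use the claim, or the bound on $f_i(P_i)$ if the vertex is isolated. The restriction on the vertices of $U$ is already imposed by $W_{\cK[U]}$.
\end{proof}

\subsection{Changing the reference measure}

Let $\Pi=f\prod_{i<j}W_{ij}$, a measure on $[N]^V$. By Lemma \ref{graph}, its mass is $1+\Od$. We show that $\pi$, about which we know little, can be replaced by $\Pi$.

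\begin{lemma}\label{ref}
We have $\E_\nu\log(\pi/\Pi)\le \Od$.
\end{lemma}
\begin{proof}
The function $\log(\pi/\Pi)$ is a sum of functions of pairs. We will perturb $\Pi$ slightly so that its pair marginals agree with those of $\nu$ to high precision.

Let $S,S'\subset V$ with $|S|\le2=|S'|$, and let $|\varphi(x_S)|\le1$. We first show that, outside a set of negligible $\nu$-measure,
\begin{equation}\label{mix}
\frac{(\varphi\Pi)_{S'}}{\nu_{S'}}=\E_\nu[\varphi\mid x_{S\cap S'}]+\Od .
\end{equation}
For $S\subset S'$ this follows from Lemma \ref{graph}, with $\Psi$ the indicator of the set where $\Pi_{S'}/\nu_{S'}$ is too large or too small. Otherwise we may assume that $\varphi\ge0$. As $m\ge4$, we may also enlarge $S$ to a pair without changing $S\cap S'$. For $0\le\Psi(x_{S'})\le1$, delete all other pairs by \eqref{del2} and use Lemma \ref{prune}(3). Up to negligible errors,
\[
\int\varphi\Psi\,d\Pi\le(1+\Od)\,\E[W_SW_{S'}\varphi\Psi]\le(1+\Od)\,\E_\nu\big[\Psi\,\E_\nu[\varphi\mid x_{S\cap S'}]\big].
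\]
This gives the upper bound in \eqref{mix}. For the lower bound, apply it to $1-\varphi$ and subtract from the case $\varphi=1$.

Given a function $R$ with $|R-1|\le1/2$, put $e_S=(\nu-R\Pi)_S/\nu_S$ for $|S|\le2$. These functions are bounded by $\exp(O^*(\delta^{-2}))$, and $\E_\nu[e_S\mid x_{S_0}]=e_{S_0}$ for $S_0\subset S$. Suppose that $\theta\ge\zeta^3$ and that $|e_S|\le\theta$ outside a negligible set for every pair $S$. By Markov's inequality, the same holds for all $S$ with $2\theta$ in place of $\theta$. Let $\bar e_S$ be $e_S$ truncated to $[-2\theta,2\theta]$; the change is negligible in $L^1(\nu)$. Add $\sum_Sa_{|S|}\bar e_S$ to $R$, where
\[
a_2=1,\qquad a_1=-(m-2),\qquad a_0=\tbinom{m-1}2 .
\]
Comparing coefficients gives $\sum_Sa_{|S|}e_{S\cap S'}=e_{S'}$ for every pair $S'$. So by \eqref{mix}, the new $e_{S'}$ is $O^*(\theta\sqrt\delta)$ outside a negligible set, while $R$ has changed by $O^*(\theta)$.

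Start with $R=1$ and $\theta=\Od$. After a bounded number of rounds, $R=1+\Od$ everywhere and every $e_S$ has $L^2(\nu)$-norm at most $2\zeta^3$.

On the support of $\Pi$, write $\psi=\log(\pi/\Pi)=\sum_{i<j}\log(g_{ij}/W_{ij})-\log Z$. Each term has $L^2(\nu)$-norm at most $2\zeta^{-2}$. This follows from Lemma \ref{prune}(1), the bound on $\log(1/Z)$, and the inequality $x\log^2x\le1$ on $[0,1]$. By Cauchy--Schwarz, $\E_\nu\psi=\int\psi R\,d\Pi+O^*(\zeta)$. Finally, $\log x\le x-1$ gives
\[
\int\psi R\,d\Pi=\int\log\frac{\pi}{R\Pi}\,R\,d\Pi+\int R\log R\,d\Pi\le1-\int R\,d\Pi+\Od=\Od.\qedhere
\]
\end{proof}

Put $g'=\prod_{i<j}e^{-1/\delta^2}W_{ij}$. The corresponding reference measure $\pi'$ is $\Pi$ normalized. We have $J(\nu,f,g)=\Phi+\Od$ by Lemma \ref{cyl}. Also $\E_\nu\log(1/g')\le M^2/\delta^2$, since $\E_\nu\log W_{ij}\ge0$. Lemma \ref{ref} therefore gives
\begin{equation}\label{near}
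J(\nu,f,g')\le\Phi+\Od .
\end{equation}
Let $\mu'$ minimize $J(\cdot,f,g')$. By \eqref{near} and Lemma \ref{cyl}, its value is $\Phi+\Od$ and $D(\nu\|\mu')=\Od$. By Pinsker's inequality, $\nu$ and $\mu'$ are within $\eta$ in total variation.

\subsection{Counting with triple weights}

For $T=\{i,j,l\}\subset V$, define
\[
\Delta_T=f_if_jf_lW_{ij}W_{il}W_{jl},\qquad W_T=\min\{\mu'_T/\Delta_T,\ e^{1/\eps^2}\},
\]
with $W_T=0$ where $\Delta_T=0$. Note that $W_T$ is supported on $\cH_T$. A triple $S$ of a cover receives the weight $W_{\sigma S}$.

The set on which the truncation takes effect has $\Delta_T$-measure at most $e^{-1/\eps^2}$, and so $\pi'$-measure at most $3e^{-1/\eps^2}$ by Lemma \ref{graph}. Since $D(\mu'\|\pi')\le M+1$, its $\mu'$-measure is $O(M\eps^2)$. Thus
\begin{equation}\label{mass}
\int W_T\,d\Delta_T\ge1-\eps .
\end{equation}
Next, if a cylinder intersection $C\subset[N]^T$ lies in a box $B$, then
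\begin{equation}\label{spread}
\int_CW_T\,d\Delta_T\le\mu'(C)\le(1+\eps)\Delta_T(C)+e^{-\eps/(3\eta)}f(B)+\tau^{1/2}.
\end{equation}
Indeed, if $\mu'(C)^{1+\lambda/\eta}\ge e^{-\eps/(2\eta)}f(B)$, then Lemma \ref{cyl} gives $\mu'(C)\le e^{\eps/2+\Od}\pi'(C)$, and we apply \eqref{del2}. Otherwise we use the last inequality of \eqref{rect} with $y=e^{-\eps/(2\eta)}f(B)$. By integrating over level sets, \eqref{spread} extends to weights: $1_B$ may be replaced by a product of $[0,1]$-valued functions of single variables, and $1_C$ by that product times $[0,1]$-valued functions of pairs.

Suppose that every pair of the cover $\cK$ lies in at most $\eps^{-5}$ triples. Let $T\in\cK$ be a triple, and let $0\le\Psi\le1$ depend on the variables of some other face. Fix the variables outside $T$ and apply the weighted form of \eqref{spread}. The other triples sharing a pair with $T$ have total weight at most $\exp(3\eps^{-7})\le\eps e^{\eps/(3\eta)}$. Hence
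\begin{equation}\label{del3}
\E[W_\cK\Psi]\le(1+\eps)\E[W_{\cK-T}\Psi]+\eps\, w(\cK')+\tau^{1/3},
\end{equation}
where $\cK'$ consists of the faces with at most one vertex in $T$. By \eqref{del2}, \eqref{del3} and induction on the number $|\cK|$ of faces, all such covers satisfy
\begin{equation}\label{upper}
w(\cK)\le(1+3\eps)^{|\cK|}.
\end{equation}

\begin{lemma}\label{count}
Every cover $\cK$ on at most $M$ vertices has $w(\cK)=1+\Oe$. Let $\rho$ be the distribution with density $W_\cK/w(\cK)$ with respect to $\prod f_{\sigma v}$. Then for each $S\in\cK$, the total variation distance between $\rho_S$ and $\nu_{\sigma S}$ is $\Oe$.
\end{lemma}
\begin{proof}
Partition the vertices into four sets $X,Y,Z_1,Z_2$. Let $\cF$ be the set of triples of $\cK$ that meet each of $X,Y,Z_1$, and let $\cG$ be the set of those that meet each of $X,Y,Z_2$. Writing $e(\cdot)=1-w(\cdot)$, we claim that
\begin{equation}\label{rec}
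e(\cK)\le3e(\cK-\cF)+3e(\cK-\cG)+3e(\cK-\cF-\cG)+\Oe .
\end{equation}

Denote the variables of the four sets by $x,y,z_1,z_2$, and fix $z=(z_1,z_2)$. We group the weights as follows.
\begin{itemize}
\item $F$ and $G$ are the products over $\cF$ and $\cG$, and $\Gamma(x,y)$ is the product over the remaining faces that meet both $X$ and $Y$.
\item Among the faces meeting $X$ but not $Y$, the triples have product $a(x)$. The product over the pairs, multiplied by the law of $x$, is a measure $\alpha$. Define $b(y)$ and $\beta$ symmetrically.
\item $o(z)$ is the product over the faces inside $Z_1\cup Z_2$.
\end{itemize}
Let $K=\Gamma\,k(F,G)$ and $p=2\lceil\eps^{-4}\rceil$, and define $Q(z)\ge0$ by
\[
Q(z)^{p^2}=\int\prod_{i,j=1}^pK(x_i,y_j)\,d\alpha^p\,d\beta^p .
\]
Put $p'=p/(p-1)$. H\"older's inequality, applied first in $x$ and then in $(y_1,\dots,y_p)$, gives
\begin{equation}\label{hold}
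\int Kab\,d\alpha\,d\beta\le Q(z)\|a\|_{L^{p'}(\alpha)}\|b\|_{L^{p'}(\beta)}\le(1+\eps)^2Q(z)\Big(\int a\,d\alpha\int b\,d\beta+\eps\Big).
\end{equation}
For the second inequality we used $(\sup a\cdot\sup b)^{1/p}\le\exp(M^3\eps^2)\le1+\eps$, and $v^{1-1/p}\le(1+\eps)v+\eps$ for $v\ge0$.

Let $r=\lceil1/\zeta\rceil$. Expand $\E_zQ(z)^{p^2r}$ using $r$ disjoint arrays, each with $p$ copies of $x$ and $p$ copies of $y$. The result has the form in Lemma \ref{tensor}. Here $p_1$ and $p_2$ collect the pairs joining the copies to $Z_1$ and to $Z_2$, and $\omega$ collects the factors $\Gamma$ and the pairs inside the copies. No factor involves both $z_1$ and $z_2$, because $a$, $b$ and $o$ do not occur in $Q$.

Each term in the bound of Lemma \ref{tensor} is $w(\cdot)$ of a cover with $O(M^3p^2r)$ faces, in which each pair lies in at most $2pM\le\eps^{-5}$ triples. By \eqref{upper} and Markov's inequality, $Q(z)\le1+\Oe$ outside a negligible set. Multiply \eqref{hold} by $o(z)$ and average over $z$. The exceptional set contributes a negligible amount, and \eqref{upper} bounds the right side by $1+\Oe$. The left side becomes
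\[
\tfrac18\big(3w(\cK-\cF-\cG)+3w(\cK-\cG)+3w(\cK-\cF)-w(\cK)\big),
\]
which proves \eqref{rec}.

Suppose that $\cK$ has $n\ge2$ triples, and choose the partition uniformly at random. For distinct triples $T,T'$, some partition has $T\in\cF$ and $T'\in\cG$: place their common vertices, of which there are at most two, in different sets among $X,Y$. Hence $\E|\cF||\cG|\ge4^{-6}n(n-1)$, and some partition has $|\cF|,|\cG|\ge4^{-7}n$. After $O(\log M)$ levels of \eqref{rec} we reach covers with at most one triple. These have $e\le\Oe$ by Lemma \ref{graph} and \eqref{mass}. Since $9^{O(\log M)}$ is polynomial in $M$, we get $e(\cK)\le\Oe$. Together with \eqref{upper}, this proves the first assertion.

Now let $\Psi$ be the indicator of an event depending on $x_S$. Deleting all triples and then all pairs not contained in $S$ gives $\rho(\Psi)\le\E[W_{\cK[S]}\Psi]+\Oe$. The last expectation is at most $\mu'_{\sigma S}(\Psi)$ if $|S|=3$. It equals $\nu_{\sigma S}(\Psi)$ if $|S|=2$, and $f_{\sigma S}(\Psi)$ if $|S|=1$. In each case it is at most $\nu_{\sigma S}(\Psi)+\eta$.
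\end{proof}

\subsection{The costs of the faces}

Define
\[
\ell_T=\log W_T,\qquad \ell_{ij}=\eta\log W_{ij},\qquad\ell_i=\lambda\log(Nf_i),\qquad c(S)=\E_\nu(\ell_S)_+ .
\]
Let $\rho$ be given by Lemma \ref{count} for the complex of all faces of $V$. From $D(\nu\|\rho)\ge0$, $D(\nu\|\pi')\ge0$ and $D(\nu\|f)\ge0$ we obtain, in turn,
\[
D(\nu\|\pi')\ge\sum_T\E_\nu\ell_T-\Oe,\quad \eta D(\nu\|f)\ge\sum_{i<j}\E_\nu\ell_{ij}-\eps,\quad\lambda D(\nu\|u)\ge\sum_i\E_\nu\ell_i .
\]
So $\sum_S\E_\nu\ell_S\le\Phi+1$ by \eqref{near}. Each negative part $(\ell_S)_-$ has mean at most $4$, by the two entropy inequalities at the start of the section. For triples, apply them to $\Delta_T/\mu'_T=(\Delta_T/\nu_T)(\nu_T/\mu'_T)$. For pairs, apply the first one directly. For vertices, use $u_i/f_i=(u_i/\nu_i)(\nu_i/f_i)$ and $D(\nu\|f)\le(M+1)/\eta$. Hence $\sum_Sc(S)\le\Phi+1+4m^3\le\Phi+E$.

Now fix $\sigma:V'\to V$, and note that $c(\sigma)\le6M^6$. Let $\cK$ consist of the faces of $V'$ on which $\sigma$ is injective. The corresponding $\rho$ is supported on solutions of $\sigma^*\cH$. By Lemma \ref{count}, the variable $L=\sum_{S\in\cK}\min\{(\ell_{\sigma S})_+,M^7\}$ has $\rho$-mean at most $c(\sigma)+1$. So $L\le c(\sigma)+2$ with probability at least $M^{-7}$. Let $\rho'$ be $\rho$ conditioned on this event. On this event no term is truncated, and thus $\sum_S\ell_{\sigma S}\le c(\sigma)+2$.

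Take $f''=\prod f_{\sigma v}$, let $g''$ be the product of $e^{-1/\delta^2}W_{\sigma S}$ over the pairs of $\cK$, and let $\pi''$ be the corresponding reference measure. Write $L_j$ for the $\rho'$-mean of $\sum_{|S|=j}\ell_{\sigma S}$, so that $L_j\le c(\sigma)+2$. The normalizing constants of $\rho$ and $\pi''$ are close to $1$ once the scalar factors in $g''$ are removed. Therefore
\begin{align*}
D(\rho'\|\pi'')&\le L_3+7\log M+1\le M^7,\\
\big|D(\rho'\|f'')-D(\rho'\|\pi'')-L_2/\eta\big|&\le1,\\
D(\rho'\|u)&=D(\rho'\|f'')+L_1/\lambda .
\end{align*}
In particular $D(\rho'\|f'')\le M^8/\eta$, and $\E_{\rho'}\log(1/g'')\le M^2/\delta^2-L_2/\eta\le M^2/\delta^2+M^8$. Adding the four terms of $J$ gives
\[
\Phi(\sigma^*\cH)\le L_1+L_2+L_3+7\log M+2\le c(\sigma)+E .
\]
This completes the proofs of Theorems \ref{cost} and \ref{blow}.\hfill$\square$

\section{Proof of Theorem \ref{parts}}

Fix a $q$-coloring of the triples of $[N]$, and give color $1$ to triples with a repeated entry. Implicit constants in this section depend only on $q$ and the number of parts. We may assume that $n$ is large. Let $V$ be a set of $m=n^{O(1)}$ \emph{slots}, and let $M=m^{O(1)}$. Both exponents will be chosen at the end. Since $n$ is large, $E\le m^4$.

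A \emph{configuration} is a partition of $V$ into \emph{classes}, with a color assigned to every three distinct classes. We identify it with the system requiring each triple of slots from distinct classes to receive the assigned color. A configuration $\cH'$ \emph{refines} $\cH$ if its partition refines that of $\cH$ and it retains all the constraints of $\cH$.

Suppose that $\cH'$ refines $\cH$ and that $\sigma:V\to V$ maps each class of $\cH$ into itself. Then $\sigma^*\cH'$ is a configuration refining $\cH$, whose classes are the nonempty preimages of the classes of $\cH'$. We call it a \emph{selection from $\cH'$ over $\cH$}. Thus, inside each class of $\cH$, we may keep any nonempty collection of classes of $\cH'$ and redistribute all the slots among them.

\begin{lemma}\label{select}
Let $a\ge E$ and $\Phi(\cH')\le\min\{M,\Phi(\cH)+a\}$. Then every selection from $\cH'$ over $\cH$ has $\Phi\le\Phi(\cH)+m^9a$.
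\end{lemma}
\begin{proof}
Apply Theorem \ref{cost} to $\cH'$. Write $c(\sigma)=c_1(\sigma)+c_2(\sigma)$, where $c_1$ is the contribution of the faces meeting each class of $\cH$ at most once. For a choice $v=(v_A)$ of one slot in each class $A$ of $\cH$, let $\sigma_v$ map $A$ to $v_A$. Then $\sigma_v^*\cH'=\cH$, and so
\[
\Psi(v):=c(\sigma_v)-\Phi(\cH)+E\ge0 .
\]
If $\sigma$ preserves the classes, then $c_1(\sigma)$ is the mean of $c(\sigma_v)$ when the $v_A$ are independent and $v_A$ is the image under $\sigma$ of a uniform slot of $A$. Take $\sigma$ to be the identity. Since $c(\mathrm{id})\le\Phi(\cH)+a+E$, we find that both $c_2(\mathrm{id})$ and the uniform mean of $\Psi$ are at most $3a$.

As $\Psi\ge0$, its conditional mean given at most three coordinates lies in $[0,3m^3a]$. Moreover, $\Psi$ is a sum of functions of at most three coordinates. Inclusion--exclusion therefore gives
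\[
\Psi=\sum_{|I|\le3}\ \sum_{I'\subset I}(-1)^{|I\setminus I'|}\,\E[\Psi\mid v_{I'}]\le24m^6a .
\]
So every class-preserving $\sigma$ has $c_1(\sigma)\le\Phi(\cH)-E+24m^6a$. Each term of $c_2(\sigma)$ is also a term of $c_2(\mathrm{id})$, so $c_2(\sigma)\le3m^3a$. Theorem \ref{cost} now gives the result.
\end{proof}

Call a refinement \emph{cheap} if it raises $\Phi$ by $m^{O(1)}$. A succession of $m^{O(1)}$ cheap refinements is cheap. By Lemma \ref{select}, so is a selection from a cheap refinement over the starting configuration. We nest these operations only to bounded depth, and the resulting exponents do not depend on $M$. Hence $M$ can be chosen larger than every value of $\Phi$ that occurs.

Any prescribed division of a class into two classes can be realized by a cheap refinement. Indeed, the solutions are partitioned according to the colors of all triples of slots. By Lemma \ref{basic}, some refinement into singletons raises $\Phi$ by at most $2m^3\log q$, and we then make a selection. To \emph{split} a class $R$ is to separate one slot $b$ from it in this way. The \emph{color of another class $A$ at this split} is the color of $(A,\{b\},R\setminus\{b\})$. It is inherited by $(A,\{b\},\{b'\})$ for each $b'$ that is later split from $R\setminus\{b\}$.

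\begin{lemma}\label{game}
Fix $h\ge1$ and $z\ge0$. Let $A_1,\dots,A_h$ be classes of $\cH$, each with at least $n^{C(q,h,z)}$ slots, and let $\mathcal Z$ be a set of at most $z$ other classes. Divide each $A_i$ arbitrarily into $n$ nonempty sets. Then $\cH$ has a cheap refinement that makes exactly these divisions and has the following property. Among the new classes and the classes of $\mathcal Z$, the color of any three, not all inside one $A_i$, depends only on the classes of $\cH$ containing them.
\end{lemma}
\begin{proof}
It suffices to find a cheap refinement in which each $A_i$ contains $n$ classes with the stated property, since a selection over $\cH$ then gives the prescribed division. Call such a refinement \emph{successful}. Put $n'=q^zn$.

We use induction on $h$, for all $z$. If $h=1$, split $n'$ slots from $A_1$ one after another. At some $n$ of these splits the classes of $\mathcal Z$ have the same colors, and so the refinement is successful.

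Let $h\ge2$. A \emph{bundle} is a tuple of $h-1$ classes, one inside each of $A_1,\dots,A_{h-1}$. Its \emph{type} at a split is the vector of the colors of its classes. Number the possible types $1,\dots,Q$, where $Q=q^{h-1}$. We prove the following for $0\le j\le Q$.

\medskip\noindent\textbf{Claim.} \emph{Suppose that a refinement $\cH_0$ of $\cH$, in which the classes of $\mathcal Z$ are undivided, has a class $R\subset A_h$ with at least $2+jn^Qn'$ slots. Suppose also that we are given $n^{Q-j}$ disjoint bundles whose classes have at least $n^{j+C(q,h-1,z+1)}$ slots. Then some cheap refinement of $\cH_0$ either is successful, or makes a single split of $R$, and no other division, at which all the given bundles have type at most $Q-j$.}
\medskip

For $j=0$ any split will do. Assume the claim for $j$, and consider its hypothesis for $j+1$. Apply the lemma for $h-1$ to each bundle in turn, with $\mathcal Z\cup\{R\}$ in place of $\mathcal Z$, dividing each of its classes into $n$ nearly equal sets. This divides the bundle into $n$ bundles, which we call a \emph{cluster}. Now apply the claim for $j$ to all these smaller bundles, $n^Qn'$ times in succession, each time splitting what remains of $R$. We are done if a successful refinement appears.

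\textit{Case 1: at some split, every cluster contains a bundle of type less than $Q-j$.} Stop there and make a selection over $\cH_0$. Keep one such bundle from each cluster. Inside $R$, keep the slot just split off, as a class of size one, and the remainder class. This is the second outcome of the claim for $j+1$.

\textit{Case 2: at every split, some cluster consists entirely of bundles of type $Q-j$.} One cluster does so at $n'$ splits. At $n$ of these, the classes of $\mathcal Z$ have the same colors. Let $b_1,\dots,b_n$ be the slots separated at these $n$ splits. We check that they and the classes of this cluster have the required property.
\begin{itemize}
\item Triples containing at most one $b_l$ are covered by the lemma for $h-1$, since every $b_l$ inherits the colors of $R$.
\item For $l<l'$, the color of $(A,\{b_l\},\{b_{l'}\})$ is the color of $A$ at the split of $b_l$. If $A\subset A_i$ is a class of the cluster, this is the $i$th coordinate of type $Q-j$. If $A\in\mathcal Z$, it is independent of $l$ by our choice.
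\end{itemize}
So the refinement is successful, and the claim follows.

Finally, apply the claim with $j=Q$ to the bundle $(A_1,\dots,A_{h-1})$ and $R=A_h$. No bundle has type at most $0$, so we obtain a successful refinement.
\end{proof}

Take $m=hn^{C(q,h,0)}$. The configuration with one class has $\Phi=0$. Divide it into $h$ equal classes and apply Lemma \ref{game}. The resulting configuration has $\Phi\le M$, so its solutions have density at least $e^{-M/\lambda}=\exp(-n^{O(1)})$ by Lemma \ref{basic}. If $N\ge2^{n^C}$ with $C$ large, this exceeds $m^2/N$, and some solution is injective. Taking the value of one slot from each class gives $h$ homogeneous parts of size $n$.\hfill$\square$

\begin{proof}[Proof of Corollary \ref{grid}]
Given a $q$-coloring of $K_N\square K_N$, color the triple $x<y<z$ by the ordered pair of colors of the edges $(x,z)(y,z)$ and $(x,y)(x,z)$. Theorem \ref{parts} gives two homogeneous parts of size $2n$. They contain $n$-sets, one from each part, with one lying entirely below the other. Call the lower one $A$ and the upper one $B$. Then $A\times B$ is monochromatic in each direction.
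\end{proof}

\section{Concluding remarks}

Our results determine tower heights, and the exponents they give are large. In particular, we do not obtain the bound $\log b(h,t,\gamma)=O_h(t^2\log(1/\gamma))$ suggested by random 3-graphs, and for fixed $h$ and $\gamma$ the bound in \cite{M} is stronger than Theorem \ref{blow}. We have also treated only triples.

Theorem \ref{parts} does not decide whether the two-color or three-color Ramsey number of the complete 3-graph is double exponential, because $C(q,h)$ grows too quickly with $h$. It does show that a double exponential construction must depend on the triples inside the parts, for any fixed number of colors and parts.

\end{document}
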